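\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{An Open Set of Critical Spin Systems on the Square Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study nearest neighbor spin systems on $\Z^2$ given by a symmetric $q\times q$ matrix of Boltzmann weights. The main result, Theorem 1.4, shows that for large $q$ there is a nonempty open set of such matrices, each of which has an ergodic Gibbs measure whose correlations tend to zero but are not summable. A massless phase therefore needs neither the tuning of a parameter nor an internal symmetry. This is a rigorous classical counterpart of a prediction of Plamadeala, Mulligan and Nayak. The proof rests on an infrared bound for arbitrary local currents, obtained by combining reflection positivity in the axes with reflection positivity in the diagonals.
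\end{abstract}

\section{Introduction}
Let $S$ be a set with $q$ elements and $M$ a symmetric $q\times q$ matrix with positive entries. A Gibbs measure for $M$ is a probability measure on configurations $\sig\in S^{\Z^2}$ whose conditional law in any finite set, given the spins outside it, is proportional to
\be \label{A1}
\prod_{\{x,y\}} M(\sig_x,\sig_y) \ .
\ee
The product runs over the nearest neighbor bonds which meet the set. Any symmetric pair interaction between neighbors, together with any constant external field, can be put in this form. These models are thus parametrized by an open cone in a space of dimension $q(q+1)/2$.

At high temperature \cite{dob}, and in the low temperature regime of Pirogov and Sinai \cite{ps}, correlations in the pure phases decay exponentially. Slow decay is familiar in two situations. Either a parameter has been tuned, as at the Ising critical point, or the model has an internal symmetry, as in the Kosterlitz-Thouless phase constructed by Fr\"ohlich and Spencer \cite{fs}. The question of whether criticality can occur with neither tuning nor symmetry is posed for field theories in \cite{nak}. Plamadeala, Mulligan and Nayak \cite{pmn} predicted, from a computation of scaling dimensions, that certain quantum wires remain gapless under all weak perturbations. For the models (\ref{A1}) the question is whether the set of critical matrices $M$ can have an interior point. We shall prove that it can.

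We write $|x|_1$ for the $\ell_1$ norm on $\R^2$, measure distances in the plane with it, and put $B(x,r)=\{y\in\Z^2:|y-x|_1\le r\}$. A \emph{local function} is a bounded real function of finitely many variables. It is \emph{supported} in a set if it depends only on variables located in that set. For
\be \label{B1}
e\in\{e_1,\ e_2,\ e_1+e_2,\ e_1-e_2\} \ , \quad a\in\Z \ ,
\ee
the reflection $\Theta$ in the line $x\cdot e=a$ preserves $\Z^2$. We call a translation invariant measure, with expectation $\langle\cdot\rangle$, \emph{reflection positive} (RP) if it is invariant under all these reflections and
\be \label{C1}
\langle F\,\Theta F\rangle \ \ge \ 0 \quad \text{for all local $F$ supported in } \{x\cdot e\ge a\} \ .
\ee
Periodic boundary conditions give (\ref{C1}) for the two axes or for the two diagonals, according to how the torus is placed \cite{fils}. We need all four directions in a single measure.

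\begin{theorem}
If $M$ is invertible, then $M$ has an ergodic RP Gibbs measure.
\end{theorem}

A \emph{$1$-form} is a function on directed bonds with $A(x,y)=-A(y,x)$. We write $[A,A']$ for the sum of $A(b)A'(b)$ over all bonds, each counted once, and $\|A\|^2=[A,A]$. We put $\na\psi(x,y)=\psi(y)-\psi(x)$, and denote by $dA(z)$ the circulation of $A$ around the plaquette with lower left corner $z$. A \emph{current of range $r$} is a random real $1$-form $P$ such that $P(x,y)$ is a local function supported in $B(x,r)$, and such that the map from configurations to $P$ commutes with all symmetries of $\Z^2$.

The infrared bound of Fr\"ohlich, Simon and Spencer \cite{fss} controls the gradient of a field which enters the energy quadratically. With four mirror directions there is a bound of this kind for every current.

\begin{theorem}
There is an absolute constant $C$ with the following property. Let $r$ and $w\ge 8r$ be powers of $2$, and let $P$ be a current of range $r$ with $|P|\le1$. Then for every RP measure,
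\be \label{D1}
\Big\langle \Big(\sum_{y\in[0,w)^2}P(y,y+e_1)\Big)^2\Big\rangle \ \le \ Cr^2w^2 \ .
\ee
\end{theorem}

\begin{rem}
The inequality (\ref{D1}) may be viewed as a lattice version of the unitarity bound for vector fields \cite{mack}. Axial and diagonal mirrors are also used together, for other purposes, in \cite{adc,qiu}. In $\S3$ we prove a stronger form of (\ref{D1}), with a small constant when $P$ is rarely nonzero.
\end{rem}

We now define our models. Let $\cL\subset\R^N$ be a lattice, $\la$ the Euclidean length of its shortest nonzero vector, and $\cL^*=\{k:k\cdot\cL\subset2\pi\Z\}$. For a large absolute constant $\Lambda$ we require that
\be \label{E1}
\la^2 \ \ge \ \Lambda N \ , \qquad |k|^2 \ \ge \ \Lambda \quad \text{for all } k\in\cL^*\setminus\{0\} \ .
\ee
The first condition suppresses vortices and the second suppresses terms which break the symmetry. For small $N$ they are incompatible. The idea of meeting both by means of a unimodular lattice without short vectors is taken from \cite{pmn}. By the Conway-Thompson theorem \cite[Chapter II, Theorem 9.5]{mh}, there are self-dual lattices in $\R^N$ whose minimal squared length is at least $(1+o(1))N/2\pi e$, and hence at least $N/20$ for large $N$. Multiplying such a lattice by $\sqrt{20\Lambda}$ we obtain (\ref{E1}), provided also $N\ge11\Lambda^2$.

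We take $S$ to be a finite subset of the torus $\R^N/\cL$. We say $S$ is \emph{$\ve$-fine} if the torus can be partitioned into measurable cells $\Omega_s\ni s$, $s\in S$, of equal volume and of diameter at most $\ve$. The weights are
\be \label{F1}
M(s,t) \ = \ v(t-s)K(s,t) \ , \qquad v(\phi) \ = \ \sum_{\om\in\phi+\cL}e^{-|\om|^2/2} \ ,
\ee
where $K$ is a symmetric matrix. Thus $M$ is an arbitrary perturbation of a discretized Villain weight. Given $\sig$, we define an $\R^N$ valued $1$-form $\om$ by choosing $\om(x,y)\in\sig_y-\sig_x+\cL$, independently for different bonds, with probability proportional to $e^{-|\om(x,y)|^2/2}$. We continue to write $\langle\cdot\rangle$ for the joint expectation, and denote the first component of $\om$ by $\om^1$. For an integer $w\ge1$ let
\be \label{G1}
\psi_w(x)=\Big(1-\frac{|x_1|}{w}\Big)_+\Big(1-\frac{|x_2|}{w}\Big)_+ , \quad
Y_w=[\om^1,\na\psi_w] \ , \quad Y_w^\perp=\sum_z\psi_w(z)\,d\om^1(z) \ .
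\ee
The variables $Y_w$ and $Y_w^\perp$ measure the longitudinal and the transverse fluctuations of $\om^1$ at scale $w$.

\begin{theorem}
There are absolute constants $\Lambda$ and $c_0>0$ such that for every $\cL$ satisfying (\ref{E1}) there is an $\ve>0$ with the following property. Let $S$ be $\ve$-fine, and let $K$ be positive definite with $|K(s,t)-1|<\ve$ for all $s,t$. Then for every RP Gibbs measure of (\ref{F1}) and $w=2^{12j}$ with $j$ large,
\be \label{H1}
\langle (Y_w^\perp)^2\rangle \ \le \ c_0 \ , \qquad \langle Y_w^2\rangle \ \ge \ 2c_0 \ .
\ee
\end{theorem}

If the correlations of $\om^1$ were summable, the two expectations in (\ref{H1}) would have the same limit as $w\to\infty$. This leads to our main result.

\begin{theorem}
For every sufficiently large $q$ there are a nonempty open set $\mathcal U$ of symmetric $q\times q$ matrices with positive entries, and a function $f:S\times S\to\R$, with the following property. Every $M\in\mathcal U$ has an ergodic Gibbs measure for which
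\be \label{I1}
G(x) \ = \ \max_{a,b\in\{1,2\}}\big|\,{\rm cov}\{f(\sig_0,\sig_{e_a}),\ f(\sig_x,\sig_{x+e_b})\}\big|
\ee
satisfies
\be \label{J1}
\sum_{x\in\Z^2}G(x)^2 \ < \ \infty \ , \qquad \liminf_{R\to\infty}\ \frac1R\sum_{|x|_1\le R}|x|_1\,G(x) \ > \ 0 \ .
\ee
In particular $G(x)\to0$, while $\sum_xG(x)=\infty$ and $\limsup_{x\to\infty}|x|_1^2\,G(x)>0$.
\end{theorem}

\begin{rem}
The measure of Theorem 1.4 is not a finite mixture of periodic measures with summable covariances. If it were, each covariance in (\ref{I1}) would be the sum of a periodic function and a summable one, and the first part of (\ref{J1}) would force the periodic function to vanish. Hence the models which have finitely many pure phases, all with exponential decay, are not dense.
\end{rem}

\begin{rem}
The set $\mathcal U$ is open in the space of all symmetric matrices, so it allows for arbitrary small external fields. We do not treat perturbations which break the symmetries of $\Z^2$ or have longer range. We also do not prove that the Gibbs measure is unique, and the value of $q$ which the proof gives is very large.
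\end{rem}

For finitely many states, the closest earlier theorem we know is that of \cite{fs} on clock models. It gives an interval of temperatures with power law decay, but a field which breaks the symmetry is expected to destroy this phase \cite{jkkn}. The later proofs of a Kosterlitz-Thouless phase \cite{ahps,el}, and the sharp results on scaling limits and exponents \cite{bpr,oai,pw}, also concern models with an internal symmetry. The arguments for spin models in \cite{fs,ahps,el} pass to a dual model with positive weights. For a general $K$ in (\ref{F1}) the dual weights are complex, so in $\S4$ we control the vortices directly, using the bound on currents. In $\S5$ we control the symmetry breaking terms by a variant of the expansion of \cite{fs}, whose tolerance of arbitrary phases was exploited in \cite{gs}. We replace the combinatorial part of that expansion by a measure due to Shearer \cite{sh,ss}.

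\section{Proof of Theorem 1.1}
In this section constants may depend on $M$ and on the local functions involved. We write $\tau_z$ for translation by $z$, and $\langle\cdot\rangle_n$ for the expectation given by (\ref{A1}) on the torus $\Z^2/n\Z^2$. The first lemma transfers inequalities from the torus to the plane, in the spirit of \cite{bk,hp}.

\begin{lem}
Let $H>0$ be a local function of the spins and $k\ge1$ an integer. Suppose that for infinitely many multiples $n$ of $k$,
\be \label{A2}
\Big\langle\prod_{z\in k\Z^2/n\Z^2}\tau_zH\Big\rangle_n \ \le \ \kappa^{(n/k)^2} \ .
\ee
Then $\langle\log H\rangle\le\log\kappa$ for every translation invariant Gibbs measure.
\end{lem}
\begin{proof}
The law of the spins in $[0,n)^2$ under a Gibbs measure has density at most $e^{Cn}$ with respect to the torus measure. Only $O(n)$ factors in (\ref{A2}) involve spins near the boundary of this square. Jensen's inequality therefore gives $(n/k)^2\langle\log H\rangle\le(n/k)^2\log\kappa+Cn$.
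\end{proof}

\begin{lem}
If $M$ is invertible, every translation invariant Gibbs measure is invariant under the reflections in horizontal and vertical lattice lines, and satisfies (\ref{C1}) for them.
\end{lem}
\begin{proof}
It suffices to consider the reflection $\Theta$ in the line $x_1=0$. The column transfer matrix of the torus is $T=DM^{\otimes n}D$, where $D$ is multiplication by $\prod_iM(s_i,s_{i+1})^{1/2}$. It is symmetric and invertible. If an operator $O$ acts only on the coordinates in an interval, then $TOT^{-1}$ and $T^{-1}OT$ act only on the coordinates within distance $2$ of that interval, and do not depend on $n$ once $n$ is large.

For $H=\prod_{i=-r}^rf_i$, with $f_i$ a local function of the column $x_1=i$, we put
\be \label{B2}
O_H \ = \ (T^{-r}f_{-r}T^{r})\cdots(T^{r}f_rT^{-r}) \ , \quad\text{so that}\quad T^rO_HT^r \ = \ f_{-r}Tf_{-r+1}\cdots Tf_r \ .
\ee
The last operator is the transfer matrix of the strip $|x_1|\le r$ with $H$ inserted. Hence $H\mapsto O_H$ extends linearly to all local functions. Each $O_H$ acts on a bounded interval, and $O_{HH'}=O_HO_{H'}$ when $H$ and $H'$ are far apart in the vertical direction. We also have $O_{\Theta H}=O_H^*$, and $O_{F\Theta F}=O_F^*O_F$ when $F$ is supported in $\{x_1\ge0\}$.

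Suppose that $O_H+O_H^*\ge0$. Then $\|1-tO_H\|\le1+Ct^2$ for $t>0$. Let $k$ be a large multiple of $4$, and let $O$ be the tensor product of the $n/k$ vertical translates of $1-tO_H$ by multiples of $k$. By H\"older's inequality for traces,
\be \label{C2}
\Big\langle\prod_{z\in k\Z^2/n\Z^2}(1-t\tau_zH)\Big\rangle_n
= \frac{{\rm Tr}\,(T^{k/2}OT^{k/2})^{n/k}}{{\rm Tr}\,T^n} \le \|O\|^{n/k} \le (1+Ct^2)^{(n/k)^2} .
\ee
Lemma 2.1 gives $\langle\log(1-tH)\rangle\le Ct^2$ for small $t$, whence $\langle H\rangle\ge0$. We obtain invariance by taking $H=\pm(F-\Theta F)$, and (\ref{C1}) by taking $H=F\,\Theta F$.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Consider (\ref{A1}) on the torus with periods $n(e_1+e_2)$ and $n(e_1-e_2)$. A diagonal reflection fixes two diagonals of this torus pointwise, and these separate it into two halves. Given the spins on the two diagonals, the halves are independent and their laws are mirror images. Hence (\ref{C1}) holds for diagonal lines. Any limit point as $n\to\infty$ is a translation invariant Gibbs measure, and by Lemma 2.2 it is RP.

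The RP Gibbs measures thus form a nonempty compact convex set. Let $\mu$ be an extreme point and $A$ a translation invariant event. By translating local approximations we see that $1_A$ is an $L^2$ limit of local functions supported in any given half plane. The same is true of $F=1_A-\Theta1_A$, so (\ref{C1}) gives $0\le\langle F\,\Theta F\rangle=-\langle F^2\rangle$. Thus $A$ is almost surely reflection invariant, and it is almost surely a tail event. If $0<\mu(A)<1$, it follows that $\mu(\cdot|A)$ and $\mu(\cdot|A^c)$ are distinct RP Gibbs measures. This contradicts extremality, so $\mu$ is ergodic.
\end{proof}

\section{Currents and transfer operators}
From now on $C$ and $c$ denote positive absolute constants, and $\langle\cdot\rangle$ is an RP measure. In the case (\ref{F1}) we allow local functions to depend on $\om$, a bond being located in a set when both its endpoints are. Reflections act by $(\Theta\om)(x,y)=\om(\Theta x,\Theta y)$. The inequality (\ref{C1}) remains true. To see this, let $\om_0$ be the collection of variables of $F$ on bonds inside the mirror, and let $\pi(\cdot|\sig)$ be its conditional law, which depends only on spins in the mirror. Then $\langle F\,\Theta F\rangle=\sum_\xi\langle F_\xi\,\Theta F_\xi\rangle$, where $F_\xi=\pi(\xi|\sig)^{1/2}\langle F\,|\,\sig,\om_0=\xi\rangle$.

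We recall the construction of transfer operators \cite{os,fils}. Fix a direction $e$ from (\ref{B1}). Let $\cH_a$ be the Hilbert space obtained from the local functions supported in $\{x\cdot e\ge a\}$ and the form (\ref{C1}). If $F$ is supported in the slab $\Sigma=\{a\le x\cdot e\le b\}$, then multiplication by $F$ defines an operator $T(F):\cH_b\to\cH_a$. We denote its norm by $\|F\|_\Sigma$. Let $F_0=F,F_1,F_2,\dots$ be the images of $F$ under successive reflections into the adjacent slabs. Then
\be \label{A3}
\|F\|_\Sigma \ \le \ \big\|\,|F|\,\big\|_\Sigma \ , \qquad \|F\|_\Sigma \ = \ \limsup_{n\to\infty}\ \langle F_0F_1\cdots F_{2n-1}\rangle^{1/2n} \quad\text{if } F\ge0 \ .
\ee
Indeed, with $A=T(F)^*T(F)$ and $n$ a power of $2$, repeated use of the Schwarz inequality gives $(H,AH)\le\|H\|^{2-2/n}(H,A^nH)^{1/n}$ for local $H$. Also $(H,A^nH)\le\sup|H|^2\langle|F_0\cdots F_{2n-1}|\rangle$. This bounds the norm from above. The lower bound follows from $\langle F_0\cdots F_{2n-1}\rangle=(1,(T(F)T(F)^*)^n1)$.

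By (\ref{A3}) the norm is monotone on nonnegative functions, and $\|T(1)\|=1$. Hence it does not increase when the slab is enlarged. If $F^{(k)}$ are supported in parallel slabs $\Sigma_k$ with disjoint interiors, composition of operators gives the chessboard estimate
\be \label{B3}
\Big\langle\prod_kF^{(k)}\Big\rangle \ \le \ \prod_k\|F^{(k)}\|_{\Sigma_k} \ .
\ee
When $b-a$ is even we identify $\cH_b$ with $\cH_a$ by translation in the direction $e$. Then $T(F)^*=T(\Theta F)$, where $\Theta$ is the reflection in the middle line of the slab. The operators $T(1)$ for different widths commute. If the width is divisible by $4$, then $T(1)$ is the square of a self-adjoint contraction, so $0\le T(1)\le1$.

Let $\Sigma(e,x,\rho)=\{y:|(y-x)\cdot e|\le\rho\}$. For $F\ge0$ supported in $B(x,r)$ we define
\be \label{C3}
\|F\|_{x,r} \ = \ \max_e\ \|F\|_{\Sigma(e,x,4r)} \ ,
\ee
the maximum being over the four directions (\ref{B1}). Events are identified with their indicator functions. The quantity (\ref{C3}) is monotone, subadditive, invariant under the symmetries of $\Z^2$, and at least $\langle F\rangle$. It does not increase when $B(x,r)$ is replaced by a ball containing it.

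\begin{lem}
Let $F,F'\ge0$ be supported in balls $B(y,r),B(y',r)\subset B(x,R)$, where $|y-y'|_1\ge24r$. Then $\|FF'\|_{x,R}\le\|F\|_{y,r}\|F'\|_{y',r}$.
\end{lem}
\begin{proof}
Fix $e$ and put $u=y-y'$. If $|u\cdot e|\ge8r$, the slabs $\Sigma(e,y,4r)$ and $\Sigma(e,y',4r)$ have disjoint interiors, and we compose their operators. Otherwise choose a direction $e'$ with $|e\cdot e'|=1$. Since $|u|_1\ge24r$ and $|u\cdot e|<8r$, we have $|u\cdot e'|\ge8r$. The same holds for the mirror image of $u$.

In (\ref{A3}), applied to $FF'$ and $\Sigma(e,x,4R)$, the images of $x$ have $e'$ coordinates at least $4R$ apart, and $R\ge13r$. Hence the slabs with normal $e'$ and half width $4r$, centered at the images of $y$ and $y'$, all have disjoint interiors. We now apply (\ref{B3}) in the direction $e'$.
\end{proof}

\begin{proposition}
Let $P,r,w$ be as in Theorem 1.2, and put $\del=\|\,|P(0,e_1)|\,\|_{0,r}$. Let $Z$ be a convex combination of the variables
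\be \label{D3}
\frac1w\sum_{y\in x+[0,w)^2}P(y,y+e_1) \ , \qquad |x|_1\le w \ .
\ee
Then $Z$ is supported in $B(0,4w)$, and for all $t>0$,
\be \label{E3}
\langle Z^2\rangle \ \le \ Cr^2\del^{1/2} \ , \qquad \big\|\{|Z|\ge t\}\big\|_{0,8w} \ \le \ Cr\del^{1/4}/t \ .
\ee
\end{proposition}
\begin{proof}
Define the vector $p(x)=\frac12\sum_{|u|_1=1}P(x,x+u)\,u$. For each $e$, the function $p(x)\cdot e$ changes sign under reflection in the line through $x$ with normal $e$. We estimate the sum of $p\cdot e_1$ first along a column, using the diagonal mirrors, and then across columns, using the vertical ones.

If $0\le U\le1$ and $A^*=-A$, then $(U\xi,A\xi)=-((1-U)\xi,A\xi)$ for real vectors $\xi$. It follows that
\be \label{F3}
\|(U+A)\xi\|^2 \ \le \ \|U\xi\|^2+\|(1-U)\xi\|^2+2\|A\xi\|^2 \ \le \ (1+2\|A\|^2)\|\xi\|^2 \ .
\ee
Let $e=e_1\pm e_2$ and $Q=p(x)\cdot e$, and work in the slab $\Sigma(e,x,4r)$. Then $T(Q)$ is antisymmetric, $|Q|\le2$, and $|Q|$ has norm at most $2\del$. For $|t|\le1/2$ we have $|e^{tQ}-1-tQ|\le2t^2|Q|$. Since $\del\le1$, the inequality (\ref{F3}) with $U=T(1)$ and $A=tT(Q)$ gives $\|T(e^{tQ})\|\le e^{8\del t^2}$. Now $p\cdot e_1$ is the average of the two diagonal components of $p$. From the Schwarz inequality and (\ref{B3}) we conclude that
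\be \label{G3}
\Big\langle\exp\sum_kt_k\,p(x_k)\cdot e_1\Big\rangle \ \le \ \exp\Big(8\del\sum_kt_k^2\Big) \ , \qquad |t_k|\le1/2 \ ,
\ee
whenever $|(x_k-x_l)\cdot(e_1\pm e_2)|\ge8r$ for all $k\ne l$ and both signs.

Put $n=w/8r$. For $k\le n$ a power of $2$, let
\be \label{H3}
X_k \ = \ \sum_{i=0}^{k-1}\sum_{l=0}^{n-1}p(8ri,8rl)\cdot e_1 \ .
\ee
We regard $X_k$ as supported in the vertical slab $-4r\le x_1\le8rk-4r$. It is odd about the middle line of this slab, so $T(X_k)$ is antisymmetric. Let $V$ be the operator $T(1)$ for a vertical slab of width $w$, and set $B_k=VT(X_k^2)V$. This is the operator of $X_k^2$ in the slab widened by $w$ on each side.

In the widened slab for $k=1$, the points which occur in the mirror images of $X_1$ satisfy the hypothesis of (\ref{G3}). By (\ref{A3}), the function $e^{\pm tX_1}$ has norm at most $e^{8\del nt^2}$ there. If $n\del^{1/2}\ge1$, we take $t=\frac12(n\del^{1/2})^{-1/2}$ and use $X_1^2\le t^{-2}(e^{tX_1}+e^{-tX_1})$. Otherwise we use $X_1^2\le n\sum_l|p(0,8rl)\cdot e_1|$, which has norm at most $n^2\del$. In both cases
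\be \label{I3}
\|B_1\| \ \le \ Cn\del^{1/2} \ .
\ee

Next, $X_{2k}$ is the sum of $X_k$ and its translate into the adjacent slab. With $U$ the operator $T(1)$ for width $8rk$, we obtain the quadratic form inequality
\be \label{J3}
B_{2k} \ = \ B_kU+UB_k+2VT(X_k)^2V \ \le \ 2\|B_k\| \ ,
\ee
since the square of an antisymmetric operator is nonpositive. We claim that $\|B_{2k}\|$ is the top of the spectrum of the self-adjoint operator $B_{2k}$. By (\ref{A3}), the spectral measure of the vector $1$ has $\|B_{2k}\|$ or $-\|B_{2k}\|$ in its support. All its moments are expectations of nonnegative functions. If only the negative point were in the support, the high odd moments would be negative. This proves the claim. Hence $\|B_{2k}\|\le2\|B_k\|$, and (\ref{I3}) gives $\|B_n\|\le Cn^2\del^{1/2}$.

The sum in (\ref{D3}) equals a sum of $(8r)^2$ translates of $X_n$, plus $2w$ boundary terms of the form $\pm P/2$. The square of the sum of the boundary terms has norm at most $w^2\del$. All the slabs involved lie in $\Sigma=\Sigma(e_1,0,4w)$. By the Schwarz inequality for sums and convexity of the square,
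\be \label{K3}
\|Z^2\|_\Sigma \ \le \ Cw^{-2}\big[(8r)^4n^2\del^{1/2}+w^2\del\big] \ \le \ Cr^2\del^{1/2} \ .
\ee
This gives the first part of (\ref{E3}). It also shows that $A=\{|Z|\ge t\}$ satisfies $\|A\|_\Sigma\le\alpha$, where $\alpha=\min(1,Cr^2\del^{1/2}/t^2)$.

It remains to bound the norm of $A$ in the slabs $\Sigma(e,0,32w)$. For $e=e_1$ it is at most $\alpha$. For diagonal $e$ we discard the odd numbered images in (\ref{A3}). The others are translates of $A$ which lie in disjoint translates of $\Sigma$, so by (\ref{B3}) the norm is at most $\alpha^{1/2}$. For $e=e_2$ the images lie in diagonal slabs of half width $32w$ with disjoint interiors. The diagonal case and (\ref{B3}) again give the bound $\alpha^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
We apply the first part of (\ref{E3}) to the variable (\ref{D3}) with $x=0$, and use $\del\le1$.
\end{proof}

\section{Vortices and transverse fluctuations}
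In this section $M$ is given by (\ref{F1}), where $K$ is any positive definite matrix with positive entries, and $\langle\cdot\rangle$ is an RP Gibbs measure. We assume $\la^2\ge\Lambda N$ with $\Lambda$ large. The first lemma is Gaussian domination, proved by the argument of \cite{fss,bfs}.

\begin{lem}
For every finitely supported $\R^N$ valued $1$-form $A$,
\be \label{A4}
\langle e^{[\om,A]}\rangle \ \le \ e^{\|A\|^2/2} \ .
\ee
If $J$ is a real $1$-form supported in $B(x,r)$ with $\|J\|\le1$, then for $t>0$,
\be \label{B4}
\big\|\{\,|[\om,J]|\ge t\,\}\big\|_{x,r} \ \le \ 2^{N/2}e^{-t^2/4} \ .
\ee
\end{lem}
\begin{proof}
On a torus of even side, let $Z(A)$ be the partition function with bond weights $v(\sig_y-\sig_x-A(x,y))K(\sig_x,\sig_y)$. The Fourier coefficients of $v$ are positive, and $K(s,t)=\sum_\beta g_\beta(s)g_\beta(t)$ with real $g_\beta$. Hence
\be \label{C4}
v(t-s-a)K(s,t) \ = \ \sum_{k\in\cL^*}\sum_\beta\hat v(k)\,e^{-ik\cdot a}\ \overline{e^{ik\cdot s}g_\beta(s)}\ e^{ik\cdot t}g_\beta(t) \ .
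\ee
Cut the torus into halves along two parallel lines which bisect bonds, and insert (\ref{C4}) on the cut bonds. The Schwarz inequality gives $Z(A)^2\le Z(A^+)Z(A^-)$. Here $A^\pm$ vanishes on the cut bonds, agrees with $A$ on one half, and is its mirror image on the other.

The function $Z$ is continuous and periodic, so it has a maximizer $A$ with the fewest nonzero entries. If $A\ne0$, we cut through a bond on which it is nonzero. Then $A^+$ and $A^-$ are maximizers, and one of them has fewer nonzero entries, a contradiction. Thus $Z(A)\le Z(0)$ for all $A$.

For finitely supported $A$ let $H_A=\prod v(\sig_y-\sig_x-A(x,y))/v(\sig_y-\sig_x)$, the product being over bonds. On expanding the product in (\ref{A2}), we see that $H=1-t+tH_A$ satisfies (\ref{A2}) with $\kappa=1$, for $0<t<1$ and large even $k$. Letting $t\to0$ in Lemma 2.1 gives $\langle H_A\rangle\le1$. This is (\ref{A4}), because $\langle e^{[\om,A]}|\sig\rangle=e^{\|A\|^2/2}H_A$.

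The mirror images $J_k$ of $J$ which occur in (\ref{A3}) have disjoint supports. We apply (\ref{A4}) to $A=\sum_{k<n}\zeta_kJ_k/\sqrt2$ and average over independent standard Gaussian vectors $\zeta_k\in\R^N$. The result is $\langle\exp\sum_{k<n}|[\om,J_k]|^2/4\rangle\le2^{Nn/2}$, and (\ref{B4}) follows from (\ref{A3}).
\end{proof}

The vorticity $m=d\om$ takes values in $\cL$. We remove its neutral clusters one scale at a time. Plaquettes are labeled by their lower left corners. Let $\ell_j=2^{12j}$ and $V_0=\{z:m(z)\ne0\}$. Given $V_j$, a \emph{$j$-cluster} is a nonempty set $\cC\subset V_j$ such that
\be \label{D4}
{\rm diam}\,\cC\le100\ell_j , \quad {\rm dist}(\cC,V_j\setminus\cC)>100\ell_j , \quad \sum_{\cC}m=0 , \quad \max_{\cC}|m|\le\la\ell_j .
\ee
Distinct $j$-clusters are disjoint. We obtain $V_{j+1}$ from $V_j$ by deleting all of them. By induction, the event $\{z\in V_j\}$ is supported in $B(z,2\ell_j)$. We put
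\be \label{E4}
u_j \ = \ \|\{z\in V_j\}\|_{z,2\ell_j} \ .
\ee

For a $j$-cluster $\cC$, consider the $1$-forms supported in the smallest rectangle containing the plaquettes of $\cC$, and having circulation $m1_\cC$. One such form is obtained by moving each charge along a dual path in the rectangle to a fixed plaquette. Its $\ell_2$ norm is at most $C\la\ell_j^4$. Let $P_\cC$ be the unique such form of least $\ell_2$ norm, and let $P_j$ be the sum of $P_\cC$ over all $j$-clusters.

This construction commutes with the symmetries of $\Z^2$. A cluster contributes to $P_j(x,y)$ only if it lies in $B(x,202\ell_j)$, and there are at most $C$ such clusters. Hence each component of $P_j$ is a current of range $r_j=512\ell_j$, and
\be \label{F4}
|P_j| \ \le \ C\la\ell_j^4 \ , \qquad \|\{P_j(x,y)\ne0\}\|_{x,r_j} \ \le \ C\ell_j^2u_j \ .
\ee
We also have
\be \label{G4}
d\om_j \ = \ m1_{V_j} \ , \qquad\text{where}\quad \om_j \ = \ \om-\sum_{i<j}P_i \ .
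\ee

With $w=\ell_j$, we define the averaged increment of a $1$-form $A$ along the segment from $x$ to $x+we_a$, $a=1,2$, by
\be \label{H4}
IA \ = \ \frac1{w^2}\sum_{y\in x+[0,w)^2}\ \sum_{k=0}^{w-1}A(y+ke_a,\,y+(k+1)e_a) \ .
\ee
Then $IA=[A,J]$ with $\|J\|\le1$. Up to a symmetry of $\Z^2$, it is a convex combination of the sums (\ref{D3}). For $i<j$ we have $8r_i\le w$. So Proposition 3.1 and (\ref{F4}) show that each component $P$ of $P_i$ satisfies
\be \label{I4}
\langle(IP)^2\rangle^{1/2} \le C\la\ell_i^{11/2}u_i^{1/4} \ , \qquad \|\{|IP|\ge t\}\|_{x,8w} \le C\la\ell_i^{11/2}u_i^{1/4}/t \ .
\ee

\begin{proposition}
Let $u=e^{-\la^2/32}$. If $\Lambda$ is sufficiently large, then $u_j\le u\,\ell_j^{-28}$ for all $j\ge0$.
\end{proposition}
\begin{proof}
We have $m(z)=[\om,J]$ with $\|J\|=2$, and $2^{N/2}\le u^{-1/2}$ if $\Lambda\ge32$. Hence (\ref{B4}) gives
\be \label{J4}
\|\{|m(z)|\ge\la\ell_j\}\|_{z,2} \ \le \ u^{3\ell_j^2/2} \ .
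\ee
In particular $u_0\le u$. Assume the bound holds up to level $j$, and let $w=\ell_j$. If $z\in V_{j+1}$, then $z\in V_j$ and one of the following occurs:
\begin{enumerate}
\item[(a)] There is $z'\in V_j$ with $50w<|z-z'|_1\le500w$.
\item[(b)] There is $z'\in B(z,50w)$ with $|m(z')|>\la w$.
\item[(c)] The event (a) fails, and the sum of $m$ over $V_j\cap B(z,50w)$ is not zero.
\end{enumerate}
Otherwise $V_j\cap B(z,50w)$ would satisfy (\ref{D4}). By Lemma 3.1 the first case contributes at most $Cw^2u_j^2$ to $u_{j+1}$. By (\ref{J4}) the second contributes at most $Cw^2u^{3w^2/2}$.

In case (c), consider the translates by $y\in[0,w)^2$ of the boundary of the square $z+[-200w,200w]^2$. The points of $V_j$ which they enclose are exactly those in $B(z,50w)$. By (\ref{G4}) the circulation of $\om_j$ around each of these contours is the same nonzero element of $\cL$. Averaging over $y$ expresses this element as a signed sum of $1600$ increments (\ref{H4}). For one of them the event $E=\{|I\om_j|\ge\la/1600\}$ occurs, and its starting point $x$ satisfies $200w\le|x-z|_1\le400w$.

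On $E$, either $|I\om|\ge\la/3200$, or some component $P$ of some $P_i$ with $i<j$ has $|IP|\ge2^{-i-1}N^{-1/2}\la/3200$. We use (\ref{B4}), (\ref{I4}), the induction hypothesis and $N\le\la^2/\Lambda$ to obtain
\be \label{K4}
\|E\|_{x,8w} \ \le \ 2^{N/2}e^{-c\la^2}+CN^{3/2}\sum_{i<j}2^i\ell_i^{11/2}u_i^{1/4} \ \le \ Ce^{-c'\la^2} \ ,
\ee
with an absolute constant $c'>0$. Lemma 3.1, with $r=8w$, applies to the events $E$ and $\{z\in V_j\}$. Adding the three cases, we have
\be \label{L4}
u_{j+1} \ \le \ C\ell_j^2u_j^2+C\ell_j^2u^{3\ell_j^2/2}+Ce^{-c'\la^2}u_j \ .
\ee
If $\Lambda$ is large, each term is at most $\frac13u\,\ell_{j+1}^{-28}$, for every $j$.
\end{proof}

\begin{proposition}
For $w=\ell_j$ and all $j\ge0$ one has $\langle(Y_w^\perp)^2\rangle\le C\la^2e^{-\la^2/64}$.
\end{proposition}
\begin{proof}
For any $1$-form $A$, the sum $\sum_z\psi_w(z)\,dA(z)$ is the average of the circulations of $A$ around $w^2$ translates of a square of side $w$. It is therefore a signed sum of four increments (\ref{H4}). By (\ref{G4}), the variable $Y_w^\perp$ equals $\sum_z\psi_w(z)m^1(z)1_{V_j}(z)$ plus four increments of $P_i^1$ for each $i<j$. We have $\sum_z\psi_w(z)=w^2$, and $\langle m^1(z)^4\rangle\le C$ by (\ref{A4}). From (\ref{I4}) and Proposition 4.1 we conclude that
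\be \label{M4}
\langle(Y_w^\perp)^2\rangle^{1/2} \ \le \ Cw^2u_j^{1/4}+C\la\sum_{i<j}\ell_i^{11/2}u_i^{1/4} \ \le \ C\la u^{1/4} \ . \qedhere
\ee
\end{proof}

\section{Symmetry breaking and longitudinal fluctuations}
We now use the second condition in (\ref{E1}). Let $S$ be $\ve$-fine and $|K-1|<\ve$, and let $\langle\cdot\rangle$ be any Gibbs measure for (\ref{F1}). We first pass to continuous spins. Given $\sig$, choose $\phi_x\in\Omega_{\sig_x}$ uniformly and independently. Given $\phi$, choose $\om'(x,y)\in\phi_y-\phi_x+\cL$ independently, with probability proportional to $e^{-|\om'(x,y)|^2/2}$.

Let $\cQ=[-10w,10w]^2$, and condition on $\phi$ outside $\cQ$. The remaining variables are $\phi$ in $\cQ$ and $\om'$ on the bonds which meet $\cQ$. Let $E_0$ denote the expectation under which they have density proportional to $e^{-\|\om'\|^2/2}$, with respect to Haar measure for $\phi$ and counting measure for $\om'$. Since the cells have equal volume, the conditional expectation is
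\be \label{A5}
E_W[\,\cdot\,] \ = \ \frac{E_0[W\,\cdot\,]}{E_0[W]} \ , \qquad W \ = \ \prod_{\{x,y\}}\frac{v(\sig_y-\sig_x)K(\sig_x,\sig_y)}{v(\phi_y-\phi_x)} \ .
\ee
Each factor is a function of $\phi_x,\phi_y$. As $v$ is positive and continuous, it tends to $1$ uniformly as $\ve\to0$.

The basic operation is an average over a spin wave, as in \cite{fs}. For a nonzero real function $a$ supported in $\cQ$ and $t\in\R^N$, consider the shift $(\phi,\om')\mapsto(\phi+at,\ \om'+t\na a)$. It preserves the Haar and counting measures. The conditional expectation $\cA$ under $E_0$, given the orbit of these shifts, is therefore
\be \label{B5}
\cA F \ = \ \int_{\R^N}F(\phi+at,\ \om'+t\na a)\,\gamma(dt) \ ,
\ee
where $\gamma$ is Gaussian with mean $-[\om',\na a]/\|\na a\|^2$ and covariance $\|\na a\|^{-2}I_N$.

Let $h_0$ be a large integer, to be chosen depending on $\cL$, and set
\be \label{C5}
h_{j+1} \ = \ h_j\lfloor h_j^{1/2}\rfloor \ , \qquad d_j \ = \ h_j^{5/4} \ , \qquad h_{-1}=d_{-1}=0 \ .
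\ee
A finite set is \emph{$\rho$-connected} if any two of its points are joined within it by steps of length at most $\rho$. A \emph{weight of level $j$} is a finite product of factors $1+g$, with $\sup|g|\le1/2$, of the following three kinds:
\begin{enumerate}
\item[(i)] \emph{Boundary factors}, supported within distance $3d_{j-1}$ of $\cQ^c$.
\item[(ii)] \emph{Neutral factors}. For each $i<j$ there is a set $F_i$ whose points are more than $4d_i$ apart. Each $x\in F_i$ carries a factor which is supported in $B(x,h_i)\subset\cQ$, and is unchanged when a constant is added to $\phi$.
\item[(iii)] \emph{Active factors} $1+g_X$, indexed by disjoint $4h_j$-connected sets $X\subset\Z^2$. The function $g_X$ is supported within distance $h_j$ of $X$, and $\sup|g_X|\le h_j^{-24|X|}$.
\end{enumerate}
If $\ve$ is small, the weight in (\ref{A5}) has level $0$. We take $X=\{x\}$ and combine the bonds from $x$ to $x+e_1$ and $x+e_2$ into one factor.

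The next lemma modifies a spin wave so that it leaves all neutral factors unchanged.

\begin{lem}
Given the sets $F_i$, $i<j$, there is a map $\Pi:\R^2\to\R^2$ which is constant on each $B(x,h_i)$, $x\in F_i$, and moves points by at most $5h_{j-1}$. It satisfies
\be \label{D5}
\|\na(\chi\circ\Pi)\|^2 \ \le \ Ch_j^2\sum_Q{\rm Lip}(\chi,3Q)^2
\ee
for every Lipschitz function $\chi$. The sum is over the squares $Q$ of a grid of side $h_j$, and $3Q$ is the concentric square of side $3h_j$.
\end{lem}
\begin{proof}
For $x\in F_i$ and $|y-x|_1\le4h_i$ let
\[
\Pi_i(y) \ = \ x+\Big(\frac{|y-x|_1}{2h_i}-1\Big)_+(y-x) \ ,
\]
and let $\Pi_i(y)=y$ elsewhere. This map collapses the ball of radius $2h_i$ to its center, moves points by at most $4h_i$, and has Lipschitz constant at most $3$. Put $\Pi=\Pi_{j-1}\circ\cdots\circ\Pi_0$. The first $i$ maps together move points by at most $5h_{i-1}\le h_i/2$, so $\Pi$ is constant on $B(x,h_i)$. If $U_i$ denotes the $6h_i$-neighborhood of $F_i$, then for every bond $(y,y')$,
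\be \label{E5}
|\Pi(y)-\Pi(y')|_1^2 \ \le \ \prod_{i<j}9^{1_{U_i}(y)} \ .
\ee
Let $\mu_k$ be the largest average of $\prod_{i<k}9^{1_{U_i}}$ over a lattice square of side $h_k$, so that $\mu_0=1$. Tile a square of side $h_{k+1}$ by squares of side $h_k$. The fraction of tiles which meet $U_k$ is at most $C(h_k/d_k)^2=Ch_k^{-1/2}$. Hence $\mu_{k+1}\le(1+Ch_k^{-1/2})\mu_k$, and $\mu_j\le2$ if $h_0$ is large. Now (\ref{D5}) follows from (\ref{E5}).
\end{proof}

A direct computation with (\ref{G1}), in which $\Delta$ is the lattice Laplacian, gives
\be \label{F5}
8/3 \ \le \ \|\na\psi_w\|^2 \ \le \ 4 \ , \qquad \sum_x|\Delta\psi_w(x)| \ \le \ 8 \ .
\ee
Let $Y_w'=[(\om')^1,\na\psi_w]$ and $\Phi=e^{isY_w'}$, where $s>0$. We denote by $\kappa_j$ the supremum of $|E_W[\Phi]|$ over all weights $W$ of level $j$.

\begin{lem}
If $\Lambda$ is a sufficiently large absolute constant and $h_0$ is large, then $\kappa_j\le\kappa_{j+1}+16s\,h_j^{-17}$.
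\end{lem}
\begin{proof}
Let $W$ have level $j$. We first separate its active factors. A \emph{polymer} is a $4d_j$-connected union $U$ of some of the sets $X$. Let $g_U$ be the product of the corresponding $g_X$. Two polymers are \emph{compatible} if their distance exceeds $4d_j$. Expanding the product and grouping into components gives
\be \label{G5}
\prod_X(1+g_X) \ = \ \sum_\Gamma\prod_{U\in\Gamma}g_U \ ,
\ee
where $\Gamma$ runs over the families of pairwise compatible polymers.

Put $p_U=h_j^{-6|U|}$. At most $(Cd_j^2)^n$ polymers of size $n$ contain a given point. Hence for each $U$,
\be \label{H5}
\sum_{U'\text{ incompatible with }U}p_{U'}e^{|U'|} \ \le \ Cd_j^2|U|\sum_{n\ge1}(Cd_j^2h_j^{-6})^n \ \le \ |U| \ .
\ee
By the theorem of Koteck\'y and Preiss \cite{kp}, condition (\ref{H5}) implies that the partition function $\sum_\Gamma\prod_{U\in\Gamma}z_U$ of any subcollection of polymers is nonzero whenever $|z_U|\le p_U$ for all $U$. By continuity it is positive at $z_U=-p_U$. Following \cite{sh,ss} we define, for a compatible family $\Gamma$,
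\be \label{I5}
\pi(\Gamma) \ = \ \sum_{\Gamma'\supset\Gamma}(-1)^{|\Gamma'\setminus\Gamma|}\prod_{U\in\Gamma'}p_U \ ,
\ee
the sum being over compatible families. This is $\prod_{U\in\Gamma}p_U$ times one of the partition functions just considered, so it is positive. Inclusion-exclusion gives $\sum_{\Gamma\supset\Gamma_0}\pi(\Gamma)=\prod_{U\in\Gamma_0}p_U$ for each compatible $\Gamma_0$. Thus $\pi$ is a probability, and (\ref{G5}) becomes
\be \label{J5}
\prod_X(1+g_X) \ = \ \sum_\Gamma\pi(\Gamma)\prod_{U\in\Gamma}(1+f_U) \ , \qquad f_U=\frac{g_U}{p_U} \ , \quad \sup|f_U|\le h_j^{-18|U|} \ .
\ee
It follows that $E_W$ is a convex combination of the expectations obtained by keeping a single term of (\ref{J5}). We fix one $\Gamma$ and treat its factors in turn.

Suppose $|U|\ge2$. Let $X'$ be a maximal subset of $U$ whose points are more than $h_{j+1}/2$ apart. Then $X'$ is $4h_{j+1}$-connected and $f_U$ is supported within distance $h_{j+1}$ of $X'$. Each point of $X'$ has another point of $U$ within distance $4d_j$, so $|U|\ge2|X'|$. Hence $\sup|f_U|\le h_j^{-36|X'|}\le h_{j+1}^{-24|X'|}$, and $1+f_U$ is an active factor of level $j+1$.

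Suppose $U=\{x\}$, and write $f=f_U$. If $x$ is within distance $2d_j$ of $\cQ^c$, then $1+f$ is a boundary factor of level $j+1$. Otherwise let $\chi(y)$ equal $1$ for $|y-x|_1\le2h_j$, vanish for $|y-x|_1\ge d_j/2$, and be linear in $\log|y-x|_1$ in between. With $\Pi$ from Lemma 5.1, the function $a=\chi\circ\Pi$ takes values in $[0,1]$, equals $1$ on $B(x,h_j)$, and vanishes outside $B(x,d_j-1)$. It satisfies
\be \label{K5}
d_j^{-1} \ \le \ \|\na a\|^2 \ \le \ C/\log h_j \ .
\ee
The upper bound comes from (\ref{D5}), and the lower bound from the Schwarz inequality along a ray from $x$.

The product $H>0$ of all the other factors is unchanged by the shifts generated by $a$. For the neutral factors of earlier levels this is because $a$ is constant on their supports. All the remaining factors are supported outside $B(x,d_j)$. On $f$ the shift acts by adding $t$ to $\phi$. Let $\bar f$ be the average of $f$ over such additions with respect to Haar measure. Expanding the periodized Gaussian density in (\ref{B5}) in a Fourier series, and using (\ref{E1}) and (\ref{K5}), we obtain
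\be \label{L5}
|\cA f-\bar f| \ \le \ h_j^{-18}\sum_{k\in\cL^*\setminus\{0\}}h_j^{-c|k|^2} \ \le \ h_j^{-18-c\Lambda/2}\sum_{k\in\cL^*\setminus\{0\}}h_0^{-c|k|^2/2} \ \le \ h_j^{-37} \ ,
\ee
provided $c\Lambda\ge38$ and $h_0$ is large. Hence $1+\cA f=(1+\bar f)(1+g')$, where $g'$ is supported in $B(x,d_j)$ and $\sup|g'|\le h_{j+1}^{-24}$. The first factor is neutral, and we put $x$ in $F_j$. The second is active at level $j+1$, with $X'=\{x\}$.

We replace $1+f$ by $1+\cA f$. This leaves $E_0[(1+f)H]$ unchanged, and that quantity is at least $E_0[H]/2$. The shift multiplies $\Phi$ by $\exp(ist_1[\na a,\na\psi_w])$. Since $\cA$ is a conditional expectation, it follows that
\begin{multline} \label{M5}
\big|E_0[H(f-\cA f)\Phi]\big| \ = \ \big|E_0[Hf(\Phi-\cA\Phi)]\big| \\
\le \ h_j^{-18}\,s\,\frac{|[\na a,\na\psi_w]|}{\|\na a\|}\,E_0[H] \ \le \ s\,h_j^{-17}\,E_0[H]\sum_{y\in B(x,d_j)}|\Delta\psi_w(y)| \ .
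\end{multline}
We make these replacements one after another. The balls $B(x,d_j)$ are disjoint, so by (\ref{F5}) the total change in the expectation of $\Phi$ is at most $16s\,h_j^{-17}$. The final weight has level $j+1$.
\end{proof}

\begin{proposition}
There is an absolute constant $s>0$ such that, if $\ve$ is small and $w$ is large depending on $\cL$, then the conditional variance of $Y_w'$ given $\phi$ outside $\cQ$ is at least $s^{-2}$.
\end{proposition}
\begin{proof}
Choose $j$ with $h_j\le w<h_{j+1}$, and let $W$ have level $j$. Put $a=\psi_w\circ\Pi$, with $\Pi$ from Lemma 5.1. Then $a$ is supported in $B(0,3w)$, and $\|\na a\|^2\le C$ by (\ref{D5}). Since $|a-\psi_w|\le5h_{j-1}/w$, we have from (\ref{F5}) that
\be \label{N5}
[\na a,\na\psi_w] \ \ge \ 8/3-40h_{j-1}/w \ \ge \ 2 \ .
\ee
Hence $|\cA\Phi|=\exp\{-s^2[\na a,\na\psi_w]^2/2\|\na a\|^2\}\le1/4$ for a suitable absolute constant $s$.

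The shifts generated by $a$ leave every factor of $W$ unchanged, except for active factors whose set $X$ meets $B(0,5w)$. There are at most $Cw^2\le Ch_j^3$ of these, so their product is within $Ch_j^{-21}$ of $1$. Therefore $\kappa_j\le1/4+Ch_j^{-21}$, and Lemma 5.2 gives $\kappa_0\le1/2$ if $h_0$ is large. Finally, any random variable $Y$ satisfies $|Ee^{isY}|\ge1-s^2{\rm Var}(Y)/2$.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
Put $c_0=1/(4s^2)$. We choose $\Lambda$ so large that the results of $\S4$ and $\S5$ apply and the bound of Proposition 4.2 is at most $c_0$. This gives the first inequality in (\ref{H1}). For the second we compare $\om'$ with $\om$.

The discrete Gaussian law on $\phi+\cL$ depends continuously on $\phi\in\R^N/\cL$ in the quadratic Wasserstein distance. Given $\phi$, we may therefore couple $\om(b)$ and $\om'(b)$, independently for different bonds, so that $\langle|\om'(b)-\om(b)|^2\,|\,\phi\rangle\le\eta^2$. Here $\eta\to0$ as $\ve\to0$. We write
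\be \label{O5}
(\om')^1-\om^1 \ = \ P+P' \ , \qquad P \ = \ \langle(\om')^1-\om^1\,|\,\sig\rangle \ .
\ee
Given $\sig$, the variables $P'(b)$ are centered, and are uncorrelated for bonds with no common endpoint. Hence $\langle[P',\na\psi_w]^2\rangle\le C\eta^2$. The form $P$ is a current of range $1$ with $|P|\le\eta$. The sum $[P,\na\psi_w]$ has four parts, according to the direction of the bond and the sign of $\na\psi_w$. Up to sign and a symmetry of $\Z^2$, each part is a convex combination of the sums (\ref{D3}). Theorem 1.2 therefore gives $\langle[P,\na\psi_w]^2\rangle\le C\eta^2$. We conclude from Proposition 5.1 that $\langle Y_w^2\rangle^{1/2}\ge s^{-1}-C\eta$, which is at least $\sqrt{2c_0}$ for small $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem 1.4]
Fix $\cL$ satisfying (\ref{E1}), and take $\ve<1$ from Theorem 1.3. Divide a fundamental parallelepiped of $\cL$ into a grid of $q_0$ congruent pieces of diameter at most $\ve/2$, listed so that consecutive pieces touch. For any $q\ge q_0$ we can cut these, in order, into $q$ cells of equal volume, each contained in two consecutive pieces. Choosing a point in each cell gives an $\ve$-fine set $S$ with $q$ elements.

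Let $\mathcal U$ be the set of matrices (\ref{F1}) with $K$ positive definite and $|K(s,t)-1|<\ve$. The map $K\mapsto M$ is a linear isomorphism of the space of symmetric matrices, so $\mathcal U$ is open. It is not empty, since we may take $K(s,t)=1+\frac\ve2\del_{s,t}$. The matrix $v(t-s)$ is positive semidefinite with positive diagonal. By the Schur product theorem every $M\in\mathcal U$ is positive definite. Theorem 1.1 then provides an ergodic RP Gibbs measure, to which Theorem 1.3 applies.

Let $f(\sig_x,\sig_y)=\langle\om^1(x,y)|\sig\rangle$. This function does not depend on $K$. It has mean zero, by antisymmetry and reflection invariance. Put $G_{ab}(x)=\langle\om^1(0,e_a)\,\om^1(x,x+e_b)\rangle$. For $x\ne0$ this equals the covariance in (\ref{I1}), because distinct bonds are conditionally independent. For a finitely supported real $1$-form $J$, with $J_a(z)=J(z,z+e_a)$, we have
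\be \label{P5}
\langle[\om^1,J]^2\rangle \ = \ \sum_{a,b,x}G_{ab}(x)R^J_{ab}(x) \ , \qquad R^J_{ab}(x) \ = \ \sum_zJ_a(z)J_b(z+x) \ .
\ee
By (\ref{A4}) the left side is at most $\|J\|^2$. Thus convolution with $G_{ab}$ is a bounded operator on $\ell_2$, which proves the first part of (\ref{J1}). In particular $|G_{ab}(0)|\le1$.

We have $Y_w=[\om^1,J]$ with $J=\na\psi_w$. Summation by parts gives $Y_w^\perp=[\om^1,J^\perp]$, where $J_1^\perp(z)=J_2(z-e_2)$ and $J_2^\perp(z)=-J_1(z-e_1)$. Both forms are supported in $[-w,w]^2$ and bounded by $1/w$, and the first differences of their components have $\ell_1$ norm at most $C$. Hence $R^J_{ab}$ and $R^{J^\perp}_{ab}$ vanish outside $B(0,4w)$ and have Lipschitz constant at most $C/w$. At $x=0$ their diagonal entries agree. Their off-diagonal entries there are $O(1/w)$, since $R^J_{12}(0)=w^{-2}$. Therefore
\be \label{Q5}
|R^J_{ab}(x)-R^{J^\perp}_{ab}(x)| \ \le \ C(1+|x|_1)/w \ .
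\ee
It follows from (\ref{H1}), (\ref{P5}) and (\ref{Q5}) that for $w=2^{12j}$ and all large $j$,
\be \label{R5}
c_0 \ \le \ \langle Y_w^2\rangle-\langle(Y_w^\perp)^2\rangle \ \le \ \frac Cw\Big[1+\sum_{|x|_1\le4w}|x|_1\,G(x)\Big] \ .
\ee
The sum is increasing in $w$, and consecutive values of $w$ have a fixed ratio. This proves the second part of (\ref{J1}). That lower limit would be zero if $G$ were summable, by dominated convergence, and also if $G(x)=o(|x|_1^{-2})$.
\end{proof}

\begin{rem}
The slow decay does not come from averaging over pure phases. Proposition 5.1 is a statement about conditional variances, and conditioning does not increase the mean variance of $Y_w^\perp$ or of $Y_w'-Y_w$. Hence (\ref{R5}) and the second part of (\ref{J1}) remain true if each covariance in (\ref{I1}) is replaced by the mean of the conditional covariance given the tail $\sig$-field.
\end{rem}

\end{document}
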